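\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcounter{res}
\newtheorem{teo}[res]{Theorem}
\newtheorem{propo}[res]{Proposition}
\newtheorem{lem}[res]{Lemma}
\newtheorem{corol}[res]{Corollary}
\newtheorem{nota}[res]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Rational Points on Elliptic Surfaces of\\ Geometric Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an elliptic surface $y^2=x^3+A(t)x+B(t)$ over a number field.
When it is rational or K3, its rational points are known to become
Zariski dense over a finite extension. We prove the same for every
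surface with $\deg A\le12$ and $\deg B\le18$. This is our main result.
It settles Campana's conjecture on potential density for all elliptic
surfaces over $\PP^1$ with a section and geometric genus two, which form
the first family of Kodaira dimension one. The proof also covers
fibrations of index two. It rests on the fact that every elliptic
surface over $\PP^1$ with a section and geometric genus $p_g\ge2$
contains infinitely many bisections of genus $p_g-1$. We also prove
that, on a very general surface, the zero section is the only
multisection of smaller genus.
\end{abstract}

\noindent{\sl 2020 Mathematics Subject Classification:} \texttt{14G05,
14J27, 11G05, 14D07.}

\noindent{\sl Keywords:} Potential density, elliptic surfaces,
bisections, quadratic twists, Noether--Lefschetz loci.

\section{Introduction and main results}

The rational points of a variety $X$ over a number field $k$ are
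\emph{potentially dense} if $X(L)$ is Zariski dense for some finite
extension $L/k$. Campana \cite{Ca} conjectured that this happens exactly
for the varieties that he calls special. In particular it should happen
for every elliptic surface
\begin{equation}\label{weier}
y^2=x^3+A(t)x+B(t),\qquad 4A^3+27B^2\ne0,
\end{equation}
whatever the degrees of $A$ and $B$; see also \cite{HaT,BT1}.

In this paper an \emph{elliptic surface} is a smooth projective surface
with a relatively minimal genus one fibration $\pi:X\to\PP^1$. We do not
require a section. We write $F$ for a fibre, $\chi=\chi(\cO_X)$, and
$\nu$ for the number of multiple fibres. We assume that $\chi\ge1$, so
that $p_g=\chi-1$. The \emph{index} is the greatest common divisor of the
degrees $\Gamma\cdot F$ of the curves $\Gamma\subset X$, and a
\emph{bisection} is an irreducible curve of degree two. All these notions
refer to an algebraically closed field, and the genus of a curve is that
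of its normalization. For \eqref{weier}, $\chi$ is the height, that is,
the least integer such that there is an equation with $\deg A\le4\chi$
and $\deg B\le6\chi$.

Potential density is clear for rational surfaces. Bogomolov and Tschinkel
proved it for Enriques surfaces \cite{BT2} and elliptic K3 surfaces
\cite{BT3}, and Lai and Nakahara \cite{LN} bounded $[L:k]$ in the K3
case. This covers \eqref{weier} for $\chi\le2$. For $\chi\ge3$ the Kodaira
dimension is one. The unconditional results that we know there concern
surfaces with some additional structure, such as a section of infinite
order or an explicit multisection of low genus. Other results, over $\Q$,
depend on the parity conjecture; see \cite{D}. The proof for K3 surfaces
uses rational multisections, and Ulmer \cite{U} showed that for
$\chi\ge3$ a very general surface has none besides the zero section.

Our main result settles the case $\chi=3$ of \eqref{weier}, with no
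genericity assumption.

\begin{teo}\label{main}
Let $X$ be an elliptic surface over a number field, of index at most two
and with $\chi+\nu\le3$. Then its rational points are potentially dense.
In particular this holds for every surface \eqref{weier} with
$\deg A\le12$ and $\deg B\le18$.
\end{teo}

The cases are listed in Table~1. The surfaces with a section and $\chi=3$
depend on $28$ moduli. They include, for instance, all the twists
$f(t)y^2=x^3+ax+b$ of an elliptic curve by a squarefree sextic $f$.

\begin{center}
\begin{tabular}{|c||c|c|}
\hline
$(\chi,\nu)$ & Surface & Potential density\\
\hline
$(1,0),\ (1,1)$ & rational & classical\\
$(1,2)$ & Enriques & \cite{BT2}\\
$(2,0)$ & K3 & \cite{BT3}\\
$(2,1)$ & Kodaira dimension one, $p_g=1$ & Theorem~\ref{main}\\
$(3,0)$ & Kodaira dimension one, $p_g=2$ & Theorem~\ref{main}\\
\hline
\end{tabular}
\\[2mm] Table 1. Elliptic surfaces of index at most two with
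$\chi+\nu\le3$.
\end{center}

The starting point is an idea of Gasull, Ma\~nosa and Xarles \cite{GMX}.
The $9$-periodic orbits of the Lyness recurrences form an elliptic
surface, which happens to have $\chi=3$. To find rational points on it,
they pass to the quotient by the involution $(x,y)\mapsto(y,x)$ and
consider the bisections $x+y=S$. For $S=23/4$ two branch points
merge and the bisection has genus one. The group law then produces
infinitely many points.

On an arbitrary surface \eqref{weier} with $\chi=3$, the analogous curves
are $x=u(t)$ with $\deg u\le6$. They have $18$ branch points, and seven
pairs must merge, using the seven coefficients of $u$. It is not clear
that these equations have any nondegenerate solution. We therefore take
as unknowns the four branch points that are to remain. The conditions
become the vanishing of four periods, and their Jacobian is essentially a
Vandermonde determinant. The argument works for every $\chi$.

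\begin{teo}\label{bisec}
Let $X$ be a complex elliptic surface of index at most two. Let
$g\ge\max(1,\chi+\nu-2)$ and $r=2g+2-\nu$. Then, for a set of points
$(b_1,\dots,b_r)$ that is dense in $(\PP^1)^r$ in the Euclidean topology,
$X$ contains a bisection of genus $g$ whose normalization is branched
over $b_1,\dots,b_r$ and over the $\nu$ points with multiple fibre.
\end{teo}

For $\nu=0$, the value $\chi-2$ is the one suggested by the heuristic
count of nodes in \cite[Sec.~2]{U}. Our last theorem shows that it cannot
be lowered, even with multisections of higher degree.

\begin{teo}\label{sharp}
Let $X$ be a very general complex surface \eqref{weier} of height
$\chi\ge3$. Every irreducible curve on $X$ of degree $d\ge1$ and genus
$g$, other than the zero section, satisfies
\[
2g-2\ge(\chi-3)\,d.
\]
Consequently the least genus of such a curve is exactly $\chi-2$.
\end{teo}

The exclusion of $g=0$ is Ulmer's theorem. We stress that Campana's
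conjecture for \eqref{weier} is not decided here when $\chi\ge4$. By
Theorem~\ref{sharp}, no construction of multisections of genus at most one
can be valid for all those surfaces. What we do obtain for every $\chi$
is potential density on the symmetric powers $\Sym^nX$ with
$n\ge\max(1,\chi-2)$.

Section~\ref{prel} recalls how bisections produce rational points and
introduces a family of double covers of $X$. Theorems~\ref{bisec},
\ref{main} and \ref{sharp} are proved in Sections~\ref{secb}, \ref{secm}
and \ref{secs}, respectively. Section~\ref{cons} treats the degree of the
field extension, the ranks of the fibres and the symmetric powers.

\section{Preliminary results}\label{prel}

We use freely the basic theory of elliptic surfaces and double covers, as
found in \cite[Ch.~III and V]{BHPV}. We write $X_\eta$ for the generic
fibre of $X$ and $J$ for its Jacobian.

\subsection{Bisections from the viewpoint of the group law}

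Let $C\to\PP^1$ be a double cover over a field $k$, with involution
$\iota$. A point $P\in X_\eta(k(C))$ is the same as a morphism
$\varphi:C\to X$ over $\PP^1$, and its conjugate $P^\iota$ corresponds to
$\varphi\circ\iota$. If $P\ne P^\iota$, then $\varphi$ is birational onto
a bisection. The following lemma is a case of the criterion of saliently
ramified multisections \cite{BT1,BT2}.

\begin{lem}\label{salient}
Let $k$ have characteristic zero. Assume that $P\ne P^\iota$ and that $C$
is branched over a point where the fibre of $X$ is smooth. Then
$\delta=P-P^\iota\in J(k(C))$ has infinite order. If moreover $C(k)$ is
infinite, then $X(k)$ is Zariski dense.
\end{lem}

\begin{proof}
The maps $\varphi$ and $\varphi\circ\iota$ agree at the given ramification
point. There $J$ has good reduction and $\delta$ reduces to zero. In
residue characteristic zero reduction is injective on torsion, so
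$\delta$ has infinite order. The points $P+m\delta$, $m\in\Z$, give
distinct morphisms $\varphi_m:C\to X$ over $\PP^1$, all defined over $k$.
At most two of them have the same image. If $C(k)$ is infinite, the
closure of $X(k)$ thus contains infinitely many curves.
\end{proof}

\subsection{A family of double covers}\label{covers}

Let $X$, $g$ and $r$ be as in Theorem~\ref{bisec}, and set $N=\chi+g$. The
hypothesis on $g$ gives
\begin{equation}\label{count}
2\le N\le r.
\end{equation}
Choose the coordinate $t$ so that the fibre $F_\infty$ is smooth. Let
$\Sigma\subset\C$ be the set of critical values of $\pi$. Since the index
is at most two, the multiple fibres are double. We write them as
$F_{e_j}=2G_j$, $j=1,\dots,\nu$. Let $U$ be the connected manifold of
$r$-tuples $b$ of distinct points of $\C\setminus\Sigma$. For $b\in U$
consider the curve of genus $g$
\[
C_b:\quad s^2=D_b(t):=\prod_{j=1}^{\nu}(t-e_j)\prod_{i=1}^{r}(t-b_i).
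\]

Let $Y_b$ be the normalization of $X\times_{\PP^1}C_b$. The divisor of
$D_b$ on $X$ is $\sum F_{b_i}+2\sum G_j-(2g+2)F_\infty$. Hence
$p:Y_b\to X$ is a double cover branched exactly along the smooth divisor
$\sum F_{b_i}$, and the $Y_b$ form a smooth projective family over $U$. We
write $\iota$ for the covering involution, $R=\sum R_i$ for the
ramification divisor, and $F'$ for a fibre of $Y_b\to C_b$. The generic
fibre of this last map is $X_\eta$ with scalars extended to $\C(C_b)$.

Let $H_b\subset H^2(Y_b,\Q)$ be the subspace where $\iota^*=-1$. It is
orthogonal to an invariant ample class. So the $H_b$, with the cup product
$Q$, form a polarized variation of Hodge structure of weight two. We
denote its Hodge bundles by $\cF^2\subset\cF^1$, its Gauss--Manin
connection by $\nabla$, and we put $\nabla_i=\nabla_{\partial/\partial b_i}$.

By the canonical bundle formula, $X$ has a rational $2$-form $\Omega$ with
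divisor $(\chi-2)F_\infty+\sum G_j$. On $Y_b$ we have
\[
\operatorname{div}(p^*\Omega)=(\chi-2)p^*F_\infty+\sum p^*G_j+R,\qquad
\operatorname{div}(s)=R+\sum p^*G_j-(g+1)p^*F_\infty .
\]
Thus $\Omega/s$ has divisor $(N-1)p^*F_\infty$. Every anti-invariant form
is the product of $\Omega/s$ by a function on $X$. Therefore $\cF^2$ has
rank $N$ and consists of the forms
\begin{equation}\label{forms}
\omega[f]=\frac{f(t)\,\Omega}{s},\qquad f\in\C[t],\quad \deg f\le N-1.
\end{equation}

\section{Proof of Theorem~\ref{bisec}}\label{secb}

We look for values of $b$ such that $Y_b$ has a new divisor class of degree
one on $F'$. We follow Green's method for the density of
Noether--Lefschetz loci; see \cite{CHM} and \cite[Prop.~5.20]{V}. The work
consists in checking its infinitesimal condition for \emph{every} $X$, and
in controlling the degree of the class obtained.

\subsection{Moving one branch point}

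By Griffiths transversality, $\nabla_i\omega[f]$ is a section of $\cF^1$.
Let $\eta_i$ be the image of $\nabla_i\omega[1]$ in
$\cF^1/\cF^2\cong H^{1,1}$. The next lemma says that moving $b_i$ changes
the periods by a tensor of rank at most one. A similar phenomenon, for the
branch points of the classifying map, is the basis of Shepherd-Barron's
work \cite{SB} on the Torelli problem.

\begin{lem}\label{rankone}
For every $f$ as in \eqref{forms}, the image of $\nabla_i\omega[f]$ in
$\cF^1/\cF^2$ is $f(b_i)\,\eta_i$.
\end{lem}

\begin{proof}
Fix $b^0\in U$. By linearity it is enough to treat $f=(t-b_i^0)h$, with
$\deg h\le N-2$, and to show that $\nabla_i\omega[f]=\frac12\omega[h]$ at
$b^0$.

Let $\gamma$ be a $2$-cycle in $Y_{b^0}\setminus R$. For $b$ near $b^0$,
the cycle $p(\gamma)$ avoids the branch divisor and lifts to a cycle
$\gamma_b$ in $Y_b$ that depends continuously on $b$. Hence
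\[
\int_{\gamma_b}\omega[f]=\int_{\gamma}\omega[f]\,
\prod_{l=1}^r\Bigl(\frac{t-b_l^0}{t-b_l}\Bigr)^{1/2},
\]
where the square roots are the ones close to $1$. The derivative with
respect to $b_i$ at $b^0$ is $\frac12\int_\gamma\omega[h]$. So the class
$\nabla_i\omega[f]-\frac12\omega[h]$ vanishes on $Y_{b^0}\setminus R$. By
the Gysin sequence it is a combination of the classes of the $R_l$, which
are invariant under $\iota$. Being anti-invariant, it is zero.
\end{proof}

\begin{lem}\label{nonzero}
There is a dense open subset of $U$ where none of the $\eta_i$ vanishes.
\end{lem}

\begin{proof}
The $\eta_i$ are holomorphic sections and $U$ is connected, so it suffices
to see that none of them is identically zero. Suppose, after renumbering,
that $\eta_1\equiv0$. Fix $b_2,\dots,b_r$ and let $z=b_1-b_2$ vary in a
small punctured disc. By Lemma~\ref{rankone}, $\cF^2$ is a flat subbundle
over this disc. It carries the flat and positive definite Hermitian form
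$\|\omega\|^2=\int\omega\wedge\bar\omega$, so its monodromy is unitary.
Writing $\omega[1]$ in an orthonormal flat frame of eigenvectors, we get
\begin{equation}\label{unitary}
\|\omega[1]\|^2=\sum_{l=1}^N|z|^{2\alpha_l}|h_l(z)|^2,
\qquad 0\le\alpha_l<1,
\end{equation}
with $h_l$ holomorphic on the punctured disc.

On the other hand,
$\|\omega[1]\|^2=2\int_X\Omega\wedge\bar\Omega/|D_b(t)|$. Fix a small disc
$|t-b_2|\le\varepsilon$. The part of the integral that lies over its
complement stays bounded as $z\to0$. Over the disc, $\pi$ is smooth and
$\Omega$ has no zeros or poles. Integrating along the fibres, the
remaining part is bounded above and below by constant multiples of
\[
\int_{|u|\le\varepsilon}\frac{i\,du\wedge d\bar u}{|u|\,|u-z|}
\asymp\log\frac1{|z|}.
\]
The upper bound and \eqref{unitary} give $h_l(z)=o(1/|z|)$, so every $h_l$
extends holomorphically to $z=0$. Then \eqref{unitary} is bounded, which
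contradicts the lower bound.
\end{proof}

Notice that this argument makes no distinction between isotrivial and
non-isotrivial fibrations.

\begin{propo}\label{cone}
Let $\mathcal B\subset U$ be an open ball, over which we identify all the
spaces $H_b\otimes\R$ with a single one, $H_\R$. Then the set of
$\mu\in H_\R$ that are of type $(1,1)$ for some $b\in\mathcal B$ contains a
nonempty open cone.
\end{propo}

\begin{proof}
Take $b^0\in\mathcal B$ where no $\eta_i$ vanishes. The form $Q$ is
nondegenerate on $H^{1,1}_{b^0}$, and this space is spanned by real
classes. So there is a real $\mu_0\in H^{1,1}_{b^0}$ with
$Q(\mu_0,\eta_i)\ne0$ for all $i$. Define
\[
\Psi:H_\R\times\mathcal B\to\C^N,\qquad
\Psi_j(\mu,b)=Q\bigl(\mu,\omega[t^j](b)\bigr),\quad 0\le j\le N-1.
\]
A real class $\mu$ is of type $(1,1)$ at $b$ if and only if
$\Psi(\mu,b)=0$. We have $\Psi(\mu_0,b^0)=0$ and, by Lemma~\ref{rankone},
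\[
\frac{\partial\Psi_j}{\partial b_i}(\mu_0,b^0)
=(b_i^0)^j\,Q(\mu_0,\eta_i).
\]
This is a Vandermonde matrix with columns multiplied by nonzero constants.
By \eqref{count} it has rank $N$. By the implicit function theorem, for
every $\mu$ close to $\mu_0$ there is $b\in\mathcal B$ with
$\Psi(\mu,b)=0$. Finally, $\Psi$ is linear in $\mu$.
\end{proof}

\subsection{A class of degree one}

If $X$ has a section $O$, the next lemma holds with $\lambda_0=p^*[O]$. Its
proof is needed only for index two.

\begin{lem}\label{odd}
For every $b\in U$ there is $\lambda_0\in H^2(Y_b,\Z)$ such that
$\lambda_0\cdot F'=1$ and $p_*\lambda_0\in H^2(X,\Z)$ is of type $(1,1)$.
\end{lem}

\begin{proof}
A divisor $M$ of degree two on $X_\eta$ gives an equation $y^2=q(x)$, with
$q$ a squarefree quartic over $\C(t)$. Let $Z\to\PP^1$ be the relatively
minimal model of the twist
\[
w^2=D_b(t)\,q(x),
\]
and let $F_Z$ be a fibre. Setting $w=sy$ defines a rational map
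$Y_b\dashrightarrow Z$ of degree two, with involution
$\tau:(t,x,y,s)\mapsto(t,x,-y,-s)$.

We claim that $Z_\eta$ has a point over the completion $\K_c$ of $\C(t)$ at
each $c\in\PP^1$. There are three cases.
\begin{itemize}
\item If $c$ is not a root of $D_b$, then $D_b$ is a square in $\K_c$, and
$Z_\eta\cong X_\eta$ over $\K_c$. The fibre $F_c$ is not multiple, so it
has a component of multiplicity one. Hensel's lemma gives a point.
\item If $c=e_j$, then $X_\eta(\K_c)$ is empty, so $q(0)$ is not a square
in $\K_c$. Neither is $D_b$. Since $\K_c^*/\K_c^{*2}$ has order two,
$D_b\,q(0)$ is a square.
\item If $c=b_i$, then $X_\eta$ is an elliptic curve with good reduction
over $\K_c$, and its group of points is $2$-divisible. So $M\sim2P_0$ for
some $\K_c$-point $P_0$, and $q$ has a root in $\K_c$. This gives a point
with $w=0$. It also shows that $Z$ has a fibre of type $I_0^*$ at $c$.
\end{itemize}
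Hence every fibre of $Z$ has a component of multiplicity one. The fibres of
type $I_0^*$ show that the Euler number $12\chi(\cO_Z)$ is positive.

Next, $F_Z$ is primitive in $H^2(Z,\Z)$ modulo torsion. Indeed, let
$F_Z\equiv nG$ with $n\ge1$. Then $G$ is of type $(1,1)$, so it is the
class of a divisor. Since $K_Z$ is an integer multiple of $F_Z$, the
Riemann--Roch theorem gives $\chi(\cO_Z(G))=\chi(\cO_Z)>0$. So $G$ or
$K_Z-G$ is equivalent to an effective divisor, possibly zero. This divisor
is vertical and has square zero. By Zariski's lemma it is a rational
combination of fibres, and the coefficients are integers because each fibre
has a component of multiplicity one. Therefore $n=1$. By Poincar\'e
duality there is $\zeta\in H^2(Z,\Z)$ with $\zeta\cdot F_Z=1$.

Resolve the map $Y_b\dashrightarrow Z$ by a birational morphism
$\beta:\widetilde Y\to Y_b$ and a morphism $\psi:\widetilde Y\to Z$, with
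$\widetilde Y$ smooth. Put $\lambda_0=\beta_*\psi^*\zeta$. A general fibre
$F'$ maps isomorphically onto a fibre of $Z$, so $\lambda_0\cdot F'=1$.

Let $\omega$ be a holomorphic $2$-form on $X$. It can be written as
$u(t)\,dt\wedge dx/y$, so $\tau^*p^*\omega=-p^*\omega$. Its trace
$\psi_*\beta^*p^*\omega$ is thus zero, and
\[
p_*\lambda_0\cdot\omega=\zeta\cdot\psi_*\beta^*p^*\omega=0 .
\]
Since $p_*\lambda_0$ is real, it is of type $(1,1)$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{bisec}]
Let $\mathcal B\subset U$ be any open ball. We will find $b\in\mathcal B$
and $P\in X_\eta(\C(C_b))$ with $P\ne P^\iota$.

Take $\lambda_0$ as in Lemma~\ref{odd} at one point of $\mathcal B$ and
transport it over $\mathcal B$. Write $\lambda_0=\lambda_0^++\lambda_0^-$
for its invariant and anti-invariant parts. The class $p_*\lambda_0$ on $X$
does not depend on $b$. So $\lambda_0^+=\frac12p^*p_*\lambda_0$ is of type
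$(1,1)$ for all $b\in\mathcal B$.

Let $T\subset H_\R$ be spanned by the classes $E-\iota^*E$, where $E$ is a
component of a fibre of $Y_b\to C_b$. Only the fibres over $\Sigma$
contribute. Near them $p$ is unramified, so their components deform with
$b$, and $T$ does not depend on $b\in\mathcal B$. It consists of classes of
type $(1,1)$, so $T\ne H_\R$.

Remove $T$ from the cone of Proposition~\ref{cone}. What remains is a
nonempty open cone, and so it contains balls of arbitrarily large radius.
The classes $\kappa-\iota^*\kappa$, with $\kappa\in H^2(Y_b,\Z)$, form a
lattice of full rank in $H_\R$. Hence there are $\kappa$ and
$b\in\mathcal B$ such that
\[
\mu=\lambda_0^-+\kappa-\iota^*\kappa
\]
is of type $(1,1)$ at $b$ and does not belong to $T$.

The integral class $\lambda=\lambda_0+\kappa-\iota^*\kappa$ equals
$\lambda_0^++\mu$ over $\Q$. By the Lefschetz theorem on $(1,1)$-classes it
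is the class of a divisor $\Delta$ on $Y_b$. Since the class of $F'$ is
invariant, $\Delta\cdot F'=1$. By the Riemann--Roch theorem on the generic
fibre, $\Delta$ is linearly equivalent to the sum of a section $P$ of
$Y_b\to C_b$ and a vertical divisor. If $P=P^\iota$, then the class $2\mu$
of $\Delta-\iota^*\Delta$ lies in $T$, which is false. So $P\ne P^\iota$,
and $P$ maps $C_b$ birationally onto a bisection of $X$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secm}

We first check that the bisections exist over smaller fields.

\begin{lem}\label{descent}
Suppose that the fibration in Theorem~\ref{bisec} is defined over an
algebraically closed subfield $k_0\subset\C$. Then there are $b\in U$ with
coordinates in $k_0$ and $P\in X_\eta(k_0(C_b))$ such that $P\ne P^\iota$.
\end{lem}

\begin{proof}
Choose the coordinate $t$ over $k_0$. Consider the pairs $(b,\varphi)$,
where $\varphi:C_b\to X$ is a morphism over $\PP^1$ with
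$\varphi\ne\varphi\circ\iota$. They form an open subscheme of a relative
scheme of morphisms, so they are parametrized by a scheme locally of finite
type over $k_0$. By Theorem~\ref{bisec} this scheme is not empty. Hence it
has a $k_0$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\chi+\nu\le3$, we can take $g=1$ in Theorem~\ref{bisec}. By
Lemma~\ref{descent}, over some number field $L$ there are a curve $C_b$ of
genus one and a point $P\in X_\eta(L(C_b))$ with $P\ne P^\iota$. The curve
$C_b$ is branched over $b_1$, where the fibre of $X$ is smooth. After a
further finite extension, $C_b(L)$ is infinite. By Lemma~\ref{salient},
$X(L)$ is Zariski dense.

A surface \eqref{weier} with $\deg A\le12$ and $\deg B\le18$ has index one,
$\nu=0$ and height at most three. If the height is zero, it is
geometrically the product of an elliptic curve and a line, and the result
is clear.
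\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{secs}

We use the variational method of Clemens, Ein, Voisin and Xu; see \cite{CR}
for the form used here. As in \cite{U}, the plan is to show that a curve of
small genus would come from a single hypersurface, independent of $(A,B)$,
and then to count branch points.

Let $V$ be the vector space of pairs $(A,B)$ with $\deg A\le4\chi$ and
$\deg B\le6\chi$, also regarded as binary forms. Put
\[
\mathcal W=\{(t,a,b,x,y)\in\A^5: y^2=x^3+ax+b\}.
\]
In this section $a$ and $b$ are coordinates.

\begin{lem}\label{univ}
Let $W\subset\mathcal W$ be an irreducible hypersurface that dominates the
space $\A^3$ of coordinates $(t,a,b)$, with degree $n$. For general
$(A,B)\in V$, the preimage in $W$ of the graph $\{a=A(t),\,b=B(t)\}$ has
only one component that dominates the $t$-line. This component has degree
$n$, and its genus satisfies $2g-2\ge(2\chi-2)n$.
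\end{lem}

\begin{proof}
Replace $W$ by the normalization of $\A^3$ in $\C(W)$. This changes nothing
over a dense open subset of $\A^3$. Recall Bertini's theorem
\cite[Th.~6.3]{J}: if an irreducible variety maps to an affine space with
image of dimension at least two, then the preimage of a general hyperplane
is irreducible. Apply it first to the map $(t,\dots,t^{4\chi},a)$ and then
to $(t,\dots,t^{6\chi},b)$. It follows that the preimage of a general graph
is irreducible, of degree $n$.

Let $\Phi_1,\dots,\Phi_m$ be irreducible equations for the components of the
branch divisor that are not planes $t=\mathrm{const}$. Let $d_j$ be the
degree of $\Phi_j$ in $(a,b)$, and let $n-\rho_j$ be the number of points of
$W$ over a general point of $\{\Phi_j=0\}$. Outside a subset of $\A^3$ of
dimension at most one, the cover is locally a disjoint union of maps
$(z_1,z_2,z_3)\mapsto(z_1^e,z_2,z_3)$. So a curve that avoids this subset
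acquires ramification $\rho_j$ at each transversal intersection with
$\{\Phi_j=0\}$.

We claim that
\begin{equation}\label{ram}
\sum_j d_j\rho_j\ge n/2.
\end{equation}
If $k_0$ is an algebraically closed field containing $a$, the curve
$y^2=x^3+ax+b$ has no affine point over $k_0(b)$. Indeed, it defines a
rational elliptic surface with a fibre of type $II^*$ at $b=\infty$, whose
Mordell--Weil group is trivial. Hence every geometric component of the
generic fibre of $W$ over the $t$-line has degree at least two over the
$(a,b)$-plane. By Bertini's theorem, the same holds for the components of
the preimage of a general line in a general plane $t=\mathrm{const}$. The
total ramification over this affine line is $\sum d_j\rho_j$. A connected
cover of $\A^1$ of degree $n'\ge2$ has ramification at least
$n'-1\ge n'/2$. Adding over the components gives \eqref{ram}.

The graphs through a given point of $\A^3$ form an affine subspace of $V$ of
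codimension two. So a general graph avoids any given subset of dimension at
most one and, by generic smoothness, it is transversal to each
$\{\Phi_j=0\}$. Moreover $\deg\Phi_j(t,A(t),B(t))\ge4\chi d_j$ for general
$(A,B)$, as one sees by taking $A$ and $B$ to be general constant multiples
of $t^{4\chi}$. The Riemann--Hurwitz formula and \eqref{ram} give
\[
2g-2\ge-2n+4\chi\sum_jd_j\rho_j\ge(2\chi-2)n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $V^\circ\subset V$ be the open set where the discriminant has $12\chi$
simple zeros, and let $\mathcal X\to V^\circ$ be the smooth projective
family of Weierstrass surfaces. Suppose that the inequality fails. The
curves on these surfaces form countably many families, so one family of
counterexamples dominates $V^\circ$. After cutting and shrinking it, we get
an irreducible $S$ \'etale over $V^\circ$, a smooth family of projective
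curves $\mathcal C\to S$ of genus $g$, and a morphism
$h:\mathcal C\to\mathcal X$ over $V^\circ$. It maps each fibre $C$
birationally onto a curve of degree $d$ other than the zero section, and
$2g-2<(\chi-3)d$.

Since $S$ is \'etale over $V^\circ$, the restriction to $C$ of the cokernel
of $T_{\mathcal C}\to h^*T_{\mathcal X}$ is the normal sheaf of $C\to X$.
Its quotient by torsion is a line bundle $\mathcal N$. From
$K_X\sim(\chi-2)F$ we get
\[
\deg\mathcal N\le2g-2-(\chi-2)d<-d.
\]

For $t\in\PP^1$ let $V_t\subset V$ consist of the pairs that vanish at $t$.
These spaces form a vector bundle on $\PP^1$ isomorphic to
$\cO(-1)^{10\chi}$. Adding an element of $V_t$ to $(A,B)$ does not change
the Weierstrass equation over $t$. So the pull-back of this bundle to
$\mathcal X$ is a subbundle of $T_{\mathcal X}$. On $C$ it is a sum of line
bundles of degree $-d$, and therefore it maps to zero in $\mathcal N$.

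Let $\mathcal D$ be the closure of the affine part of $h(\mathcal C)$ in
\[
\mathcal X'=\{(t,x,y,A,B)\in\A^3\times V: y^2=x^3+A(t)x+B(t)\}.
\]
It is an irreducible hypersurface, and we have just seen that at a general
point its tangent space contains $V_t$. The evaluation map
$\mathcal X'\to\mathcal W$, given by $a=A(t)$ and $b=B(t)$, is a bundle of
affine spaces with directions $V_t$. Hence $\mathcal D$ is the preimage of
an irreducible hypersurface $W\subset\mathcal W$. Since $\mathcal D$
dominates $\A^1\times V$, the hypersurface $W$ dominates $\A^3$.
Lemma~\ref{univ} now gives $2g-2\ge(2\chi-2)d$, a contradiction.

The inequality excludes $g=0$, and hence also $d=1$. For $d\ge2$ it gives
$g\ge\chi-2$. This value is attained by Theorem~\ref{bisec}.
\end{proof}

\section{Degrees, ranks and symmetric powers}\label{cons}

Part (i) of the next result is the analogue, for height three, of the
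uniform potential density proved in \cite{LN} for elliptic K3 surfaces.

\begin{corol}\label{unif}
There is an absolute constant $c$ such that the following holds for every
number field $k$ and every surface \eqref{weier} of height three over $k$,
with generic fibre $E$.

(i) The rational points are Zariski dense over an extension of $k$ of degree
at most $c$.

(ii) There is a finite extension $L/k$ such that the rank of $E_t(L)$ is
larger than the rank of $E(\bar k(t))$ for infinitely many $t\in L$.
\end{corol}

\begin{proof}
(i) Let $\mathcal H$ be the variety over $\Q$ of minimal Weierstrass pairs
$(A,B)$ of height three. Let $\mathcal H'\subset\mathcal H$ be closed and
irreducible. Embed an algebraic closure of $\Q(\mathcal H')$ in $\C$ and
apply Lemma~\ref{descent} with $g=1$. The point $\delta=P-P^\iota$ has
infinite order and satisfies $\delta^\iota=-\delta$. So over a finite
extension of $\Q(\mathcal H')$ we get a squarefree binary quartic $D$, prime
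to the discriminant, and rational functions $x(t)$ and $y(t)\ne0$ with
\[
D\,y^2=x^3+Ax+B.
\]
These data, with the stated conditions, extend over a finite cover of a
dense open subset of $\mathcal H'$. By Noetherian induction, finitely many
such covers suffice for all of $\mathcal H$. Thus for each
$(A,B)\in\mathcal H(k)$ the data exist over an extension of bounded degree.

Adjoining a root of $D$ makes $s^2=D(t)$ an elliptic curve. It has
infinitely many points over a further extension of degree at most two
\cite[Sec.~3.1]{LN}. Now apply Lemma~\ref{salient} to the point $(x,sy)$,
which differs from its conjugate.

(ii) Take $L$, $C=C_b$ and $P$ as in the proof of Theorem~\ref{main}, with
$L$ so large that $E(L(t))=E(\bar k(t))$. The point $\delta$ is
anti-invariant and of infinite order, so it is independent of $E(L(t))$. The
curve $E$ is not constant over $\bar L(C)$, because $C$ is unramified at the
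places of bad reduction. By Silverman's theorem \cite[Th.~C]{S}, the
specialization of $E(L(C))$ is injective at all but finitely many points of
the infinite set $C(L)$.
\end{proof}

Finally, Theorem~\ref{main} is the case $n=1$ of a statement that holds for
all $\chi$. The use of Jacobians in its proof follows Hassett and Tschinkel
\cite{HT}; Theorem~\ref{bisec} provides the bound on $n$.

\begin{propo}\label{sym}
Let $X$ be an elliptic surface of index at most two over a number field. If
$n\ge\max(1,\chi+\nu-2)$, then the rational points of $\Sym^nX$ are
potentially dense.
\end{propo}

\begin{proof}
Apply Lemma~\ref{descent} with $g=n$. Let $C$, $\delta$ and $\varphi_m$ be as
in Lemma~\ref{salient}, all defined over a number field $L$. The variety
$\Sym^nC$ is geometrically birational to the Jacobian of $C$. So, by
\cite[Prop.~3.1]{HT}, we may enlarge $L$ until its $L$-points are dense. It
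remains to see that $\bigcup_m\varphi_m(C)^n$ is dense in $X^n$. For this it
suffices that $(\delta(c_1),\dots,\delta(c_n))$ generate a Zariski dense
subgroup of $J_{c_1}\times\dots\times J_{c_n}$ for a Zariski dense set of
complex points $(c_1,\dots,c_n)\in C^n$.

We choose the $c_i$ one at a time, over smooth fibres. Suppose that the
property holds for $c_1,\dots,c_{i-1}$ and fails after adding $c_i$. Then a
nonzero multiple of $\delta(c_i)$ is the image of
$(\delta(c_1),\dots,\delta(c_{i-1}))$ under a homomorphism to $J_{c_i}$. If
$J$ is not isotrivial, this forces $\delta(c_i)$ to be torsion or $J_{c_i}$
to be isogenous to one of the previous curves. Both happen for only countably
many $c_i$. If $J$ is isotrivial, then on a finite cover of $C$ the section
$\delta$ becomes a map to a fixed elliptic curve. This map is not constant,
since $\delta\ne0$ vanishes over $b_1$. Its value at $c_i$ must lie in a
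countable set, so again only countably many $c_i$ are excluded.
\end{proof}

\begin{nota}
(i) The proofs do not give equations for the bisections or a value for the
constant $c$. They do not show density over the ground field itself.

(ii) Besides the surfaces with $\chi+\nu\ge4$, the fibrations of index at
least three are outside the scope of Theorem~\ref{main}, since they have no
bisections.
\end{nota}

\end{document}
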